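\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}
\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}\newcommand{\fD}{\mathfrak D}
\newcommand{\rbar}{\overline r}\newcommand{\rhobar}{\overline\rho}
\newcommand{\ovl}{\overline}\newcommand{\eps}{\varepsilon}
\newcommand{\hotimes}{\mathbin{\widehat\otimes}}
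\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ch}{Ch}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\PS}{PS}
\DeclareMathOperator{\val}{val}

\title{A tensor product theorem for the mod $p$ cohomology of definite unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the minimal level mod $p$ Hecke eigenspace of a definite unitary group of any rank is a tensor product over the places above $p$. We assume that $p$ is unramified and that the local Galois representations are generic iterated extensions of characters, possibly wildly ramified, satisfying an alcove condition. The patched module, the $p$-adic eigenspaces and the lattices in locally algebraic types factor as well. The main input is an exact formula for the Hilbert--Samuel multiplicity of the eigenspace, which comes from a nearly sharp bound on Sen weights.
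\end{abstract}

\maketitle

\section{Introduction}

Let $\pi(\rbar)$ be the Hecke eigenspace of a mod $p$ Galois representation $\rbar$ in the automorphic forms of infinite level at $p$ on a definite unitary group. At minimal level, the mod $p$ Langlands program predicts that
\[
\pi(\rbar)\cong\bigotimes_{v\mid p}\pi(\rhobar_v),
\]
where $\pi(\rhobar_v)$ depends only on the restriction $\rhobar_v$ of $\rbar$ at $v$; see \cite{BDJ,EGH}. The weight part of Serre's conjecture and Breuil's lattice conjecture, which Le, Le Hung, Levin and Morra proved for generic three-dimensional representations in \cite{LLHLM}, test this prediction on finite-dimensional subspaces.

The prediction has two halves: the eigenspace is a tensor product, and its factors are local. This paper proves the first half, for the whole eigenspace and in every rank, for a class of generic $\rbar$. It does not prove the second half.

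\subsection{Results}

\subsubsection{The tensor product theorem}
Let $n\geq2$. Let $F/F^+$ be a CM extension which is unramified at all finite places, with $F^+\neq\Q$. Suppose that $p$ is unramified in $F^+$ and that the set $S_p$ of places above $p$ splits in $F$. Fix a definite unitary group of rank $n$ which splits over $F$ and is quasi-split at all finite places. At $v\in S_p$ it is $G_v=\GL_n(F^+_v)$, with maximal compact subgroup $K_v$.

Let $\rbar:G_F\to\GL_n(\F)$ be conjugate self-dual, ramified only at split places, and adequate on $G_{F(\zeta_p)}$. Let $\pi(\rbar)$ be its eigenspace at minimal tame level (see \S\ref{sec:global}). We assume that $\pi(\rbar)\neq0$.

\begin{defn}\label{def:ord}
Let $\rhobar_v$ be upper triangular with diagonal characters $\chi_1,\dots,\chi_n$. Suppose that on inertia $\chi_a=\prod_j\omega_j^{\lambda_{a,j}+n-a}$, where the $\omega_j$ are the fundamental characters of $F_v^+$ and $\lambda$ is $p$-restricted. We call $\rhobar_v$ \emph{$N$-ordinary} if each number $\lambda_{a,j}-\lambda_{b,j}+b-a$ with $a<b$ has distance more than $N$ from $p\Z$, and one of the following holds:
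\begin{enumerate}
\item[(i)] every $\lambda_j$ is in the top restricted alcove, that is, these numbers lie between $(b-a-1)p$ and $(b-a)p$; or
\item[(ii)] $n=3$ and every $\lambda_j$ is in the lowest alcove.
\end{enumerate}
We write $\sigma_v$ for the Serre weight $F(\lambda)$.
\end{defn}

There is no condition on the extension classes. For $F^+_v=\Q_p$ the definition includes every generic upper triangular three-dimensional representation. It also includes every generic sum of characters in any dimension, after reordering.

\begin{thm}[\S\ref{sec:global}]\label{thm:A}
There is an integer $N$, depending only on $n$ and $[F^+:\Q]$, such that if $\rhobar_v$ is $N$-ordinary for all $v\in S_p$, then
\[
\pi(\rbar)\cong\bigotimes_{v\in S_p}\pi_v,\qquad
\pi_v=\Hom_{\prod_{w\neq v}K_w}\Big(\bigotimes_{w\neq v}\sigma_w,\ \pi(\rbar)\Big),
\]
as representations of $\prod_vG_v$.
\end{thm}

For instance, the multiplicity in $\pi(\rbar)$ of any Serre weight is a product of factors indexed by $S_p$.

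\subsubsection{Patched modules and lattices}
Theorem \ref{thm:A} is the closed fibre of a statement about the patched module $M_\infty$ of \cite{CEG}, formed at all places above $p$, over its ring $R_\infty$.

\begin{thm}[Theorem \ref{thm:main}, Corollary \ref{cor:lattice}]\label{thm:B}
Under the same hypotheses, there are $R_\infty$-flat $R_\infty[G_v]$-modules $M_v$ with
\[
M_\infty\cong\widehat{\bigotimes}_{v\in S_p,\,R_\infty}M_v .
\]
Hence every Banach eigenspace $\Pi_x$ is isometrically a completed tensor product over $S_p$. If a locally algebraic type $\bigotimes_v\theta_v$ occurs once in $\Pi_x$, then the lattice induced on it is a tensor product of lattices in the $\theta_v$.
\end{thm}

The last assertion applies to arbitrary Hodge--Tate weights and inertial types. The Galois representation at $x$ may be irreducible at the places above $p$.

\subsubsection{The multiplicity of the eigenspace}
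Let $\mathfrak n$ be the maximal ideal of the mod $p$ Iwasawa algebra of the first congruence subgroup of $\prod_vK_v$. Put $D=[F^+:\Q]\,n(n-1)/2$.

\begin{thm}[Corollary \ref{cor:mult}]\label{thm:C}
Under the same hypotheses,
\[
\lim_{k\to\infty}\frac{D!}{k^D}\dim\pi(\rbar)[\mathfrak n^k]=\prod_{0\leq l<i\leq n}\big(i+l(p-1)\big)^{[F^+:\Q]} .
\]
\end{thm}

For $\GL_2(\Q_p)$ the factor is $2(p+1)$, the multiplicity of two principal series.

\begin{rmk}
For $\GL_2(\Q_p)$, factorization theorems follow from the $p$-adic local Langlands correspondence; see \cite{CEG2,GN}. For other groups the earlier results concern finite-dimensional pieces, such as lattices in tame types \cite{EGS,LLHLM}. We know of no earlier factorization of the full eigenspace for $n\geq3$. Our method does not treat irreducible $\rhobar_v$ or non-minimal level. For the question of locality, see \cite{local}.
\end{rmk}

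\subsection{Methods}

\subsubsection{Local methods}
The Casimir operators act on $M_\infty$ through the Sen polynomial \cite{DPS}. Sorgdrager \cite{Sor} showed, for $\GL_2$ and quaternion units, that the symbols of Casimir operators at radii close to $1$ give several equations for the mod $p$ characteristic variety. We use his idea for $\GL_n$ and in families. The equations we obtain define a Frobenius twist of a Hitchin map.

A general fibre of this map is irreducible up to the action of a finite group. So along a general arc in $\Spec R_\infty/p$, the multiplicity of any subrepresentation is divisible by the degree of the fibre. This degree is the number in Theorem \ref{thm:C}.

A bound for the multiplicity in the other direction comes from the Galois side. We bound the Sen weights on an explicit polydisc around the ordinary locus, by running the Tate--Sen method \cite{BC} with explicit constants. The two bounds differ by a factor close to $1$, which forces equality and irreducibility along general arcs.

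\subsubsection{Global methods}
Following Pa\v{s}k\=unas \cite{Pas}, the projective envelope of an ordinary principal series turns $M_\infty$ into a free $R_\infty$-module of finite rank. Along any divisor, this module is as irreducible as possible at all places but one. So it factors in codimension one, and therefore everywhere. The Cohen--Macaulay property then carries the factorization back to $M_\infty$.

\subsection{Overview}
Section \ref{sec:bg} contains background and the axioms for $M_\infty$. Section \ref{sec:local} proves the two local results. Section \ref{sec:char} studies characteristic varieties, and \S\ref{sec:patch} proves the main theorems.

\subsection{Notation}
Let $\cO$ be the ring of integers of a large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$. A bar on a ring or module denotes reduction modulo $\varpi$, and $\val(p)=1$.

Let $k_v$ be the residue field at $v$. Let $\cJ_v$ be the set of embeddings of $F_v^+$, identified with those of $k_v$, and let $K^1_v$ be the kernel of $K_v\to\GL_n(k_v)$. For $\Sigma\subset S_p$, a subscript $\Sigma$ denotes the product, tensor product or union over $\Sigma$. We omit it when $\Sigma=S_p$, and we write $\Sigma^c$ for the complement. Put
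\[
D_\Sigma=\#\cJ_\Sigma\,\tfrac{n(n-1)}2,\qquad d_\Sigma=\#\cJ_\Sigma\,\tfrac{n(n+1)}2,\qquad
\beta_\Sigma=\prod_{0\leq l<i\leq n}\big(i+l(p-1)\big)^{\#\cJ_\Sigma}.
\]
Thus $\dim K_\Sigma=d_\Sigma+D_\Sigma$. An $N$-ordinary representation exists only if $p>N$. We use this to assume that $p$ is large in terms of $n$ and $\#\cJ$.

\section{Background}\label{sec:bg}

\subsection{Filtrations and multiplicities}
Let $\cO'$ be a finite unramified extension of $\cO$ with residue field $\F'$. Put $A=\cO'[[t_1,\dots,t_r]]$ and $\Lambda=\ovl A[[K^1_\Sigma]]$. Give each $t_i$ a positive rational weight, and give weight $1$ to $g-1$ for $g$ in a basis of $K^1_\Sigma$. Then $\gr\Lambda$ is the polynomial ring of functions on $\A^r\times\fg_\Sigma$, where $\fg_\Sigma=\prod_{j\in\cJ_\Sigma}\Mat_n$.

For a finitely generated $\Lambda$-module $X$, let $\Ch(X)$ be the support of $\gr X$. It does not depend on the good filtration, and its dimension $\dim X$ does not depend on the weights. For $s\geq\dim X$ put
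\[
e_s(X)=\lim_k s!\,k^{-s}\dim_{\F'}X/\Fil^kX .
\]
This is additive, and it is computed from the $s$-dimensional cycle of $\gr X$. Comparing filtrations shows that it is continuous in the weights. When $r=0$ we write $e(X)=e_{D_\Sigma}(X)$.

We use two facts about Cohen--Macaulay modules $X$ over $\Lambda$ or $A[[K^1_\Sigma]]$; see \cite[Appendix A]{GN}.
\begin{itemize}
\item One has $\Ext^i(Q,X)=0$ for $i<\dim X-\dim Q$. In particular $X$ is \emph{pure}: its nonzero submodules have dimension $\dim X$.
\item If the closed fibre of $X$ over the coefficient ring has dimension at most $\dim X$ minus the dimension of that ring, then $X$ is flat over it (\emph{miracle flatness}).
\end{itemize}

For rational $\tau\in(0,1)$, multiply all weights by $\tau$ and give $p$ weight $1$. This defines a valuation $\val_\tau$ on $A[[K^1_\Sigma]][1/p]$. Its completion $\fD_\tau$ has graded ring $(\gr\Lambda)[\boldsymbol\varpi^{\pm1}]$, where $\boldsymbol\varpi$ is the symbol of $\varpi$ \cite[\S4]{ST}.

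\begin{lemma}\label{lem:lift}
\begin{enumerate}
\item If $X$ is a finitely generated $\varpi$-torsion free $A[[K^1_\Sigma]]$-module, then $\gr(\fD_\tau\otimes X)\cong(\gr\ovl X)[\boldsymbol\varpi^{\pm1}]$ for all small $\tau$.
\item If $X$ is a finitely generated $\Lambda$-module which is flat over $\ovl A$, then $\gr X\cong\gr(X/(t))[t_1,\dots,t_r]$ when the $t_i$ have equal, large weights.
\end{enumerate}
\end{lemma}
\begin{proof}
Take the first three terms of a strict filtered free resolution of $\ovl X$, respectively $X/(t)$. By flatness they lift to a complex presenting $X$. In the stated range, lifting does not change the symbols of the differentials. So the graded complex is exact in the middle, and its cokernel is the graded module of the cokernel. Compare \cite{Sor}.
\end{proof}

\begin{lemma}\label{lem:const}
Let $\cN\subset\fg_\Sigma$ be a cone of dimension $D_\Sigma$, and let $X$ be flat over $\ovl A$. Suppose that $\Ch(X)\subset\A^r\times\cN$ for all weights $(\omega_i)$ in a convex set containing arbitrarily large equal weights. Then $e_{r+D_\Sigma}(X)\prod_i\omega_i=e(X/(t))$ on the closure of this set.
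\end{lemma}
\begin{proof}
On the set, the left side is an integer combination of degrees of components of $\cN$. It is also continuous, so it is constant. Lemma \ref{lem:lift}(2) gives its value.
\end{proof}

\subsection{Coordinates on the deformation ring}
Let $\rhobar_v$ be $N$-ordinary. For $a>b$ put $w_{ab}=\lceil(\lambda_{b,j}-\lambda_{a,j}+a-b)/p\rceil$. This is $a-b$ in case (i) and $1$ in case (ii). Put $w_{aa}=1$, and $w_{ab}=0$ for $a<b$. Then $w_{ac}\leq w_{ab}+w_{bc}$ for all $a,b,c$. Let $d(g)$ be the Teichm\"uller lift of $\mathrm{diag}(\chi_a(g))$.

\begin{lemma}\label{lem:coord}
The lifting ring $R_v$ of $\rhobar_v$ is a power series ring. It has coordinates, defined over $W(\F)$, which include $d_v$ \emph{normal coordinates} $x_{ab,j}$ $(a\geq b,\ j\in\cJ_v)$ with the following property. Give $x_{ab,j}$ weight $w_{ab}$. The universal lift is conjugate to a lift $\rho$ such that, for $g$ in inertia, the $(a,b)$ entry of $\rho(g)-d(g)$ lies in the ideal generated by the monomials of weight at least $w_{ab}$ in the normal coordinates.
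\end{lemma}
\begin{proof}
By genericity $H^2(\chi_a/\chi_b)=0$ for all $a,b$, and $H^0(\chi_a/\chi_b)=0$ for $a\neq b$. Choose a miniversal deformation of $\bigoplus\chi_a$ which is equivariant for the diagonal torus $T$. Its ring is a power series ring, with coordinates $x_{ab,j}$ ($a\neq b$) of $T$-weight $\epsilon_a-\epsilon_b$ and further $T$-invariant coordinates. Choose the latter so that, on the locus of sums of characters, the $x_{aa,j}$ ($j\in\cJ_v$) cut out the condition that the $a$-th character is Teichm\"uller on inertia. The $(a,b)$ entry of the deformation has $T$-weight $\epsilon_a-\epsilon_b$. The triangle inequality for $w$ gives the asserted property.

Call the $x_{ab,j}$ with $a<b$ upper coordinates. Modulo any power of the ideal of $p$ and the other coordinates, each entry is a polynomial in them, because it has fixed $T$-weight. So we may recentre the deformation at any $\F$-point of the space of upper coordinates. Conjugating $\rhobar_v$ by a dominant cocharacter gives an equivariant deformation of $\bigoplus\chi_a$ over $\F[[t]]$. Hence $\rhobar_v$ is isomorphic to such a point.

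At that point the tangent map onto $H^1(\mathrm{ad}\,\rhobar_v)$ is surjective. Indeed, it is so on the graded pieces of the filtration by $b-a$, and $H^2$ vanishes on these pieces. Conjugate by a matrix with diagonal entries $1$ and new variables off the diagonal. Diagonal conjugation is absorbed by equivariance, so we get a versal lift over a power series ring. Its dimension is that of $R_v$, so it is the universal lift.
\end{proof}

Put $I_v=(\varpi,x_{ab,j}:a\geq b)$, and let $I_\Sigma$ be the ideal generated by the $I_v$ for $v\in\Sigma$.

\subsection{Arithmetic modules}
Let $R$ be a power series ring over $\widehat\bigotimes_{v,\cO}R_v$, with maximal ideal $\fm$. For a compact module $X$ and a Serre weight $\sigma'$ of $K_\Sigma$, put $X(\sigma')=\Hom_{K_\Sigma}(\sigma',X^\vee)^\vee$.

\begin{defn}\label{def:arith}
A \emph{minimal arithmetic module} is a nonzero compact $R[G]$-module $M$ satisfying the following for all $v$.
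\begin{enumerate}
\item[(A1)] There is a power series ring $S$ over $\cO$, of dimension $\dim R-d$, and a local map $S\to R$ such that $M$ is finite projective over $S[[K]]$.
\item[(A2)] Let $V$ be a lattice in an irreducible algebraic representation of $\mathrm{Res}_{F_v^+/\Q_p}\GL_n$. Then $R_v$ acts on $(M\otimes V)_{K^1_v}$ through a reduced $\cO$-flat quotient of dimension at most $\dim R_v-d_v$. The points of this quotient have the Hodge--Tate weights attached to $V$.
\item[(A3)] The ideal $I_v$ kills $M(\sigma_v)$. The spherical Hecke algebra of $\sigma_v$ acts on $M(\sigma_v)$ through a map to $R_v/I_v$ which sends the standard generators to units.
\item[(A4)] For each Serre weight $\sigma'\neq\sigma_v$ of $K_v$, some element of $R_v\setminus I_v$ kills $M(\sigma')$.
\item[(A5)] The module $M(\sigma)$, where $\sigma=\bigotimes_v\sigma_v$, has rank at most one over $R/I$.
\end{enumerate}
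\end{defn}

We check in \S\ref{sec:global} that $M_\infty$ is such a module. Until then $M$ is any minimal arithmetic module.

Reducing the map in (A3) modulo the maximal ideal gives an ordinary Hecke character. By \cite[Theorems 3.1 and 8.6]{Her}, the corresponding quotient of the compact induction of $\sigma_v$ is an absolutely irreducible principal series $\PS_v$.

\subsection{Multiplicity functors}\label{sec:Phi}
Consider profinite $\cO[G_v]$-modules whose dual is a union of admissible smooth subrepresentations of dimension at most $D_v$. Let $P_v$ be the projective envelope of $\PS_v^\vee$ in this category. Put $E_v=\End(P_v)$ and $\Phi_v=\Hom_{G_v}(P_v,-)$. Let $\Phi_\Sigma$ be the composite of the $\Phi_v$ for $v\in\Sigma$. The formalism of \cite[\S2]{Pas} gives the following.
\begin{enumerate}
\item[($\Phi$1)] $\Phi_\Sigma$ is exact and commutes with products. So it commutes with completed base change and coinvariants for commuting actions, and it preserves flatness.
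\item[($\Phi$2)] If $X^\vee$ is admissible over $\F$ of dimension at most $D_\Sigma$, then $\dim_\F\Phi_\Sigma X$ is the number of times $\PS_\Sigma^\vee$ occurs as a subquotient of $X$. Since $e(\PS_\Sigma^\vee)$ is the number of points of the finite flag variety, this is at most $e(X)/p^{D_\Sigma}$.
\item[($\Phi$3)] A closed submodule $H'\subset\Phi_\Sigma X$ stable under the $E_v$ equals $\Phi_\Sigma X'$, where $X'\subset X$ is the closed submodule generated by the images of the elements of $H'$.
\end{enumerate}

\section{The twisted Hitchin map and Sen weights}\label{sec:local}

\subsection{The twisted Hitchin map}
Let $\varphi$ be Frobenius and put $j'=j\circ\varphi^{-1}$. Write $Y^{(p)}$ for the entrywise $p$-th power of a matrix. Define functions on $\fg_\Sigma$ by
\[
\tr\textstyle\bigwedge^i\big(Y_j+zY_{j'}^{(p)}\big)=\sum_{l=0}^ic_{i,l,j}z^l .
\]
Then $c_{i,i,j}=c_{i,0,j'}^p$. Let $c:\fg_\Sigma\to\A^{d_\Sigma}$ have as coordinates the $c_{i,l,j}$ with $0\leq l<i\leq n$. Their degrees are $i+l(p-1)$, with product $\beta_\Sigma$. The map $c$ is invariant under conjugation by $\GL_n(k_\Sigma)$. Put $\cN_\Sigma=c^{-1}(0)$.

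\begin{prop}\label{prop:hitchin}
Let $p$ be large in terms of $n$.
\begin{enumerate}
\item $\dim\cN_\Sigma=D_\Sigma$.
\item There is a dense open $\cU_\Sigma\subset\A^{d_\Sigma}$, stable under weighted scaling, over which the geometric fibres of $c$ are reduced and $\GL_n(k_\Sigma)$ permutes their irreducible components transitively.
\end{enumerate}
\end{prop}
\begin{proof}
We may take $\Sigma=\{v\}$, and we put $\cU_\Sigma=\prod\cU_v$ in general. Let $B_j$ be a conjugation-stable variety of pairs of matrices, for each $j$. Let $\mathcal F\subset\fg_v$ be defined by $(Y_j,Y_{j'}^{(p)})\in B_j$ for all $j$. Let $\mathcal P$ be the variety of tuples $(Y_j,Y_j^*,g_j)_j$ with
\[
(Y_j,Y_j^*)\in B_j,\qquad g_j\in\GL_n,\qquad g_jY_{j'}^{(p)}g_j^{-1}=Y^*_j .
\]
By Lang's theorem, simultaneous conjugation gives a $\GL_n(k_v)$-torsor
\begin{equation}\label{eq:lang}
\GL_n^{\cJ_v}\times\mathcal F\to\mathcal P .
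\end{equation}

(1) For nilpotent orbits $O,O^*$, let $B(O,O^*)$ consist of the pairs in $O\times O^*$ for which $Y+zY^*$ is nilpotent for all $z$. We claim that
\[
\dim B(O,O^*)\leq\tfrac12(\dim O+\dim O^*)+\tfrac{n(n-1)}2 .
\]
By constructibility it suffices to prove this in characteristic $0$, where we use Laumon's argument \cite{Lau}. The Higgs field $\phi=(Y+zY^*)\,dz/z(z-1)$ on $\mathbb P^1$ has residues $-Y$, $Y+Y^*$ and $-Y^*$. Take a smooth irreducible subvariety $V$ of $B(O,O^*)$ on which $Y+Y^*$ stays in one orbit $O_1$. After shrinking $V$, there is a map $\xi$ from $V\times\mathbb P^1$ to the flag variety $\mathcal B$ for which $\phi$ is strictly triangular.

The flags and residues at the three poles define a map $V\to(T^*\mathcal B)^3$. The tautological one-form pulls back to $\sum\mathrm{Res}\langle\phi,d_V\xi\rangle=0$. Hence $V$ is isotropic in $O\times O_1\times O^*$, and the claim follows.

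Now take $B_j=B(O_j,O_{j'})$. Then $g_j$ ranges over a variety of dimension $n^2-\dim O_{j'}$. By \eqref{eq:lang}, $\dim\mathcal F=\sum_j(\dim B_j-\dim O_j)\leq D_v$. These $\mathcal F$ cover $\cN_v$. Since $\cN_v$ is cut out by $d_v$ equations, it has dimension $D_v$, and $c$ is flat.

(2) A polynomial in $(Y,Y^*)$ of degree less than $p$ which is nonzero stays nonzero after the substitution $(Y,Y^*)=(Y_j,Y_{j'}^{(p)})$. So for a general point of $\fg_v$, each $Y_j$ is regular semisimple and each plane curve $\det(x-yY_j-zY_{j'}^{(p)})=0$ is smooth.

A point of $\A^{d_v}$ determines these curves. Let $B_j$ be the variety of pairs with the $j$-th curve. It is a $\mathrm{PGL}_n$-torsor over the complement of the theta divisor in a Picard variety \cite[\S3]{Bea}, so it is irreducible. The variety $\mathcal P$ is a torsor under a connected group over $\prod B_j$, so it is irreducible too. Transitivity follows from \eqref{eq:lang}.

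It remains to see that $c$ is generically smooth, since its fibres are complete intersections. As $dY^{(p)}=0$, it suffices that $Y\mapsto\det(x-yY-zY^*)$ has differential of rank $n(n+1)/2$ for some pair. The relevant minor has degree less than $p$. The image of the differential is $y$ times the span of the entries of the adjugate matrix. Take $Y$ a nilpotent Jordan block and $Y^*=\mathrm{diag}(y_a)$ with distinct $y_a$. Up to sign the nonzero entries are $y^{c-b}\prod_{a\notin[b,c]}(x-zy_a)$ for $b\leq c$, and these are linearly independent.
\end{proof}

\subsection{A bound on Sen weights}

\begin{prop}\label{prop:sen}
Let $0<\eps\leq1$, and let $\rhobar_v$ be $N$-ordinary with $N$ large in terms of $n$ and $\eps$. Let $m$ be large. At any point of the generic fibre of $\mathrm{Spf}\,R_v$ where
\[
\val(x_{ab,j})\geq(1+\eps)\,w_{ab}\,p^{1-m}\qquad\text{for all }a\geq b\text{ and all }j,
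\]
every Sen weight has valuation at least $1-m$.
\end{prop}
\begin{proof}
Put $q=\#k_v$ and
\[
s=p^{1-m},\quad \tau=(1+\eps)s,\quad\kappa=\frac{\eps}{3n^2},\quad r=\frac s{p-1},\quad r_0=\kappa r,\quad r_1=\frac{\kappa\tau}{20n}.
\]
We may assume $r\leq r_1/2$. We restrict to inertia, so the base field is the completed maximal unramified extension $L$. Fix an embedding of $L$ into a finite extension $L_1$ containing the coefficients.

\emph{Step 1: the rings.} Let $L'/L$ be the tame extension of degree $q-1$. The Galois group of $L'(\mu_{p^\infty})/L$ is $\Delta\times\Gamma$. Here $\Delta$ is cyclic of order $q-1$, and $\Gamma$ is generated by an element $\gamma$ with cyclotomic character $1+p$.

Let $\mathbf z=(\zeta_{p^m},\zeta_{p^{m+1}},\dots)\in\mathbb C_p^\flat$ and $X=[\mathbf z]-1$. For $r'\in[r_0,r_1]$, let $\val^{r'}$ be the Gauss valuation on $W(\cO^\flat_{\mathbb C_p})[1/p,1/[\mathbf z-1]]$ for which $p$ has valuation $1$ and $X$ has valuation $r'$. Complete for the minimum of these valuations, and tensor over $L$ with $L_1$. Call the result $\widetilde B$. Fontaine's map $\theta$ extends to $\widetilde B$ and is bounded by $\val^r$.

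Let $\widetilde A$ be the invariants of $\widetilde B$ under the Galois group of $L'(\mu_{p^\infty})$. It contains $X^{(p-1)/(q-1)}$. Projecting this element to an eigenspace of $\Delta$ gives an element $Y$ with the same leading term, on which $\Delta$ acts by the lift of a fundamental character $\psi$. Let $A\subset\widetilde A$ be the ring of convergent Laurent series in $Y$. Then $\widetilde A=A\oplus A^\perp$, where $A^\perp$ is the completed sum of the $[\mathbf z]^iA$ for $i\in\Z[1/p]\cap(0,1)$.

The $\mathbf z^i$ and the $(\mathbf z-1)^i$ with $0\leq i<1$ span the same lattice. So the sup norm of this decomposition differs from the given valuation by at most $r_1$. On $A$, the operator $\gamma-1$ raises $\val^{r'}$ by at least $(p-1)r'$. If $i$ has denominator $p^k$, then $\gamma^{p^{k-1}}-1$ acts on $[\mathbf z]^iA$ as $X$ times a unit, up to smaller terms. Hence $\gamma-1$ is invertible on $A^\perp$, with a loss of at most $2r_1$. Thus the Tate--Sen conditions of \cite[\S3.1]{BC} hold for $A$ and $\gamma$, with $c_1$ arbitrarily small, $c_2=r_1$ and $c_3=2r_1$.

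\emph{Step 2: descent.} Put $V_{ab}=(1-\kappa)w_{ab}\tau+\kappa(a-b)\tau/n$. These numbers satisfy the triangle inequality. So $\nu(U)=\min_{a,b}(\val(U_{ab})-V_{ab})$ satisfies $\nu(UU')\geq\nu(U)+\nu(U')$ on $\Mat_n(\widetilde B)$.

The map $g\mapsto\rho(g)d(g)^{-1}$ is a cocycle for the action on matrices twisted by $d$. By Lemma \ref{lem:coord},
\[
\nu\big(\rho(g)d(g)^{-1}-1\big)\geq\kappa\tau/n=20r_1 .
\]
The two successive approximations of \cite[\S3.2]{BC} use only this submultiplicativity and the constants $c_i$. They give a basis of $\widetilde B\otimes\rho$ on which the Galois group of $L'(\mu_{p^\infty})$ acts trivially, $\Delta$ acts by $d$, and $\gamma$ acts by a matrix $U\in\Mat_n(A)$ with $\nu(U-1)\geq0$.

\emph{Step 3: the gain from $\Delta$.} Number the embeddings so that $\omega_j=\psi^{p^j}$ for $0\leq j<\#\cJ_v$. Put $\vartheta_a=\sum_j(\lambda_{a,j}+n-a)p^j/(q-1)$. This is a convex combination of the numbers $(\lambda_{a,j}+n-a)/(p-1)$. So for $a<b$, the difference $\vartheta_a-\vartheta_b$ lies in $(w_{ba}-1,w_{ba})$, at distance at least $(N-n)/(p-1)$ from both ends.

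Let $\phi_{ab}$ be the fractional part of $\vartheta_b-\vartheta_a$. Then
\begin{equation}\label{eq:gain}
w_{ab}+\phi_{ab}-(\vartheta_b-\vartheta_a)\geq1\qquad\text{for all }a,b .
\end{equation}
Indeed, the left side is $w_{ba}$ if $a<b$, and it is $1$ otherwise.

Since $\gamma$ commutes with $\Delta$, the entry $(U-1)_{ab}$ is a sum of terms $u_kY^{(q-1)k}$ with $k\in\phi_{ab}+\Z$. If $k\geq0$, the bound at $r_0$ shows that the term has $\val^r$ at least $V_{ab}+(\phi_{ab}-\kappa)s$. If $k<0$, then $|k|\geq(N-n)/(p-1)$. The bound at $r_1$ then gives at least $V_{ab}+(N-n)(r_1-r)$, which exceeds $V_{ab}+s$ for large $N$. In both cases
\[
\val^r\big((U-1)_{ab}\big)\geq w_{ab}\tau+\phi_{ab}s-3n\kappa s .
\]
Rescale the basis so as to add $(\vartheta_a-\vartheta_b)s+3n\kappa(b-a)s$ to the valuation of the $(a,b)$ entry. By \eqref{eq:gain}, every entry of $U-1$ now has $\val^r\geq s$. For $a\geq b$ this uses $\tau-s=3n^2\kappa s$.

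\emph{Step 4: conclusion.} The semilinear operator $\gamma-1$ on $A^n$ therefore raises $\val^r$ by at least $s$. By the binomial theorem, $\gamma^{p^{m-1}}-1$ raises it by at least $\min_k(m-1-k+p^ks)=1$.

Apply $\theta$. We obtain a basis of the Sen module over $L'(\mu_{p^m})$ in which $\gamma^{p^{m-1}}$ acts linearly, by a matrix congruent to $1$ modulo $p$. The Sen operator is its logarithm divided by $\log(1+p)^{p^{m-1}}$, and this denominator has valuation $m$.
\end{proof}

Let $\Theta_{i,j}$ be the $i$-th elementary symmetric function of the Sen weights at the embedding $j$. It is a rigid analytic function on the generic fibre, with coefficients in $W(\F)[1/p]$. Put
\[
\tau_m=\frac1{p^m(p-1)},\qquad \val_m=\val_{\tau_m},\qquad\ell_m=\frac1{p-1}-m-1 .
\]

\begin{cor}\label{cor:sen}
Let $\lambda_0>(1+\eps)(1+n/p)$. Give each normal coordinate $x_{ab,j}$ of $R_v$ weight at least $\lambda_0w_{ab}$, and give the other coordinates any positive weights. Then $\val_m(\Theta_{i,j})>i\ell_m$ for all large $m$.
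\end{cor}
\begin{proof}
Take a monomial of $\Theta_{i,j}$. Let its coefficient have valuation $-k\in\Z$, and let $\omega$ be its weight in the sense of Lemma \ref{lem:coord}. Proposition \ref{prop:sen} gives $-k+(1+\eps)\omega p^{1-m'}\geq i(1-m')$ for all large $m'$.

Write $k=i(m+1)+l$. We must show that $\lambda_0\omega>p^m(l(p-1)+i)$. If $l<0$, the right side is negative. If $l=0$, take $m'=m+1$ to get $(1+\eps)\omega\geq ip^m$. If $l>0$, take $m'=m+2$ to get $(1+\eps)\omega\geq lp^{m+1}$.
\end{proof}

We now fix the constants. Put $h_0=4\big(\prod_{i\leq n}i!\big)^{\#\cJ}$. Choose $\eps$, $N$ and a rational $\lambda_0$ as above so that
\[
\lambda_0^d<1+1/h_0,\qquad p>h_0 .
\]
These choices depend only on $n$ and $\#\cJ$. We call weights \emph{$\Sigma$-large} if they are as in Corollary \ref{cor:sen} for all $v\in\Sigma$.

\section{Characteristic varieties of arithmetic modules}\label{sec:char}

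\subsection{Symbols of Casimir operators}
Let $\alpha_s$ be a $\Z_p$-basis of $\cO_{F_v^+}$, with trace-dual basis $\alpha_s^\vee$. Put $g_{ab,s}=\exp(p\alpha_sE_{ab})$. In the distribution algebra, the standard generators of the Lie algebra at $j$ are
\[
E_{ab,j}=p^{-1}\sum_sj(\alpha_s^\vee)\log g_{ab,s} .
\]
We take the symbols of $\sum_sj(\alpha_s^\vee)(g_{ab,s}-1)$ as the entries of $Y_j$.

At $\tau_m$, exactly the terms of degrees $p^m$ and $p^{m+1}$ dominate the logarithm. Let $\mathbf p$ be the symbol of $p$, and put $k=j\circ\varphi^{-m}$. The matrix $(E_{ab,j})$ then has valuation $\ell_m$ and symbol $\mathbf p^{-m-1}\big(Y_k^{(p^m)}+\mathbf p^{-1}Y_{k'}^{(p^{m+1})}\big)$.

By the Harish-Chandra isomorphism and (A2), there is a central element $C_{i,j}$ of the enveloping algebra which acts as $\Theta_{i,j}$ on every locally algebraic quotient of $M$. Its leading term is $\pm\tr\bigwedge^i(E_{ab,j})$. Since $\ell_m<0$, its lower terms do not affect the symbol. So $\val_m(C_{i,j})=i\ell_m$, and the symbol is
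\begin{equation}\label{eq:symbol}
\pm\,\mathbf p^{-i(m+1)}\sum_{l=0}^i\mathbf p^{-l}c_{i,l,k}^{\,p^m} .
\end{equation}

\begin{lemma}\label{lem:casimir}
Let $X$ be an $R[[K^1_\Sigma]]$-module satisfying \textup{(A2)} for $v\in\Sigma$. Suppose that $X$ is finite free over $B[[K_\Sigma^1]]$ for some power series ring $B\to R$ over $\cO$. Let $R\to A$ be a local map such that $X_A=X\hotimes_RA$ is $\varpi$-torsion free, and fix weights on $A$.

Then for large $m$ and $j\in\cJ_\Sigma$, each coefficient in $\boldsymbol\varpi$ of the $\val_m$-symbol of $C_{i,j}-\Theta_{i,j}$ kills $\gr\ovl X_A$.
\end{lemma}
\begin{proof}
We recall the argument of \cite{DPS}. Extend scalars from $B[[K^1_\Sigma]]$ to the algebra of distributions on $K^1_\Sigma$ with coefficients in the rigid functions of $B$. We get a finite free module. The ideal $\fm$ acts on it topologically nilpotently, so $\Theta_{i,j}$ acts.

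The endomorphism $C_{i,j}-\Theta_{i,j}$ is a matrix of distributions. By (A2) its entries kill all matrix coefficients of algebraic representations. These are dense in the locally analytic functions, so the endomorphism is zero. By continuity it kills $\fD_{\tau_m}\otimes X_A$. Now apply Lemma \ref{lem:lift}(1).
\end{proof}

Take $X=M$ and $A=R$. With Corollary \ref{cor:sen} and \eqref{eq:symbol}, the lemma shows that for $\Sigma$-large weights the functions $c_{i,l,j}$ with $j\in\cJ_\Sigma$ vanish on $\Ch(\ovl M)$.

In particular $\dim M/\fm M\leq D$. By (A1), $M$ is Cohen--Macaulay of dimension $\dim R+D$. So $M$ is flat over $R$. The same vanishing shows that $M$ lies in the categories of \S\ref{sec:Phi}.

\subsection{The upper bound for the multiplicity}
We use two families of representations of $G_\Sigma$:
\[
X_\Sigma=\Phi_{\Sigma^c}M\ \text{ over }R,\qquad X'_\Sigma=M(\sigma_{\Sigma^c})\ \text{ over }R/I_{\Sigma^c}.
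\]
We call $R$, respectively $R/I_{\Sigma^c}$, the \emph{base} of the family.

\begin{lemma}\label{lem:fam}
Each family $X$ is finitely generated, Cohen--Macaulay and flat over its base, with closed fibre of dimension $D_\Sigma$ if it is nonzero. For $\Sigma$-large weights, $\Ch(\ovl X)$ lies over $\cN_\Sigma$. Lemma \ref{lem:casimir} applies to $X_\Sigma$.
\end{lemma}
\begin{proof}
A sum of copies of $X'_\Sigma$ is a quotient of $M$, so it inherits the statement about $\Ch$. The module $X'_\Sigma$ is projective over $\ovl S[[K_\Sigma]]$, so it is Cohen--Macaulay of dimension $\dim R/I_{\Sigma^c}+D_\Sigma$. Miracle flatness applies.

Write $R=R_\Sigma[[t]]$ for a set of variables $t$. By (A2), choose a power series ring $B_0\to R_\Sigma$ of dimension $\dim R_\Sigma-d_\Sigma$ over which the image of $R_\Sigma$ in $\End(M_{K^1_\Sigma})$ is finite. Put $B=B_0[[t]]$.

The module $M_{K_\Sigma^1}$ is Cohen--Macaulay of dimension $\dim B+D_{\Sigma^c}$. Its closed fibre over $B$ has dimension at most $D_{\Sigma^c}$, so it is flat over $B$. As $M$ is projective over $\cO[[K_\Sigma]]$, it is flat over $B[[K^1_\Sigma]]$. By ($\Phi$1) and ($\Phi$2), $X_\Sigma$ is finite free over $B[[K^1_\Sigma]]$ and flat over $R$. It inherits (A2). So Lemma \ref{lem:casimir} and Corollary \ref{cor:sen} apply to it.
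\end{proof}

For either family $X$, let $\mu(X)$ be the rank of $X(\sigma_\Sigma)$ over the quotient of the base by $I_\Sigma$. By (A5), $\mu(X'_\Sigma)\leq1$.

\begin{prop}\label{prop:upper}
For either family, $e(X/\fm X)\leq\lambda_0^d\,\mu(X)\,\beta_\Sigma$.
\end{prop}
\begin{proof}
Give the normal coordinates at $\Sigma$ the weights $\lambda_0w_{ab}$. Give the other $r$ coordinates $u$ of the base, reduced modulo $\varpi$, a small weight $\delta$. Let $w_\Sigma$ be the product of the $w_{ab}$ over these normal coordinates. By Lemma \ref{lem:const},
\[
e(X/\fm X)=\lambda_0^{d_\Sigma}\,w_\Sigma\,\delta^r\,e_{r+\dim K_\Sigma}(\ovl X).
\]

Put $Q=\ovl X_{K^1_\Sigma}$, which has dimension at most $r$. Filter $\ovl X/\Fil^k$ by powers of the augmentation ideal of $K^1_\Sigma$. The $a$-th piece is a quotient of $\mathrm{Sym}^a(\fg_\Sigma)\otimes Q/\Fil^{k-a}Q$. Summing over $a$ gives $e_{r+\dim K_\Sigma}(\ovl X)\leq e_r(Q)$.

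As $\delta\to0$, the number $\delta^re_r(Q)$ tends to the length of $Q$ at the prime $I_\Sigma$. To see this, reduce by additivity to the case where $Q$ is a quotient by a prime. The prime $I_\Sigma$ contributes $1$. For any other prime, $Q/I_\Sigma Q$ has dimension less than $r$. Take the graded module for $I_\Sigma$ and then for $(u)$, and pass to initial monomial ideals. The resulting coordinate subspaces have dimension at most $r$ and involve at most $r-1$ of the $u$. So $e_r(Q)=O(\delta^{1-r})$.

Let $P(\sigma_\Sigma)$ be the projective cover of $\sigma_\Sigma$ for $\GL_n(k_\Sigma)$. The weight $\sigma_\Sigma$ occurs $\dim P(\sigma_\Sigma)$ times in the regular representation. So by (A4), the length of $Q$ at $I_\Sigma$ is at most $\mu(X)\dim P(\sigma_\Sigma)$.

The cover $P(\sigma_\Sigma)$ is a summand of a twisted tensor product, over the embeddings, of projective covers for the Frobenius kernel. Each of these has dimension $n!\,p^{n(n-1)/2}$ in case (i) and $12p^3$ in case (ii); see \cite[II.11]{Jan} and \cite[Chapter 10]{Hum}. In case (i), $\prod_{a>b}w_{ab}=\prod_{i<n}i!$. In both cases, therefore,
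\[
w_\Sigma\dim P(\sigma_\Sigma)\leq\Big(p^{n(n-1)/2}\prod_{i\leq n}i!\Big)^{\#\cJ_\Sigma}\leq\beta_\Sigma .\qedhere
\]
\end{proof}

Since $e(M/\fm M)>0$, we get $\mu(M)=1$. In particular $M(\sigma)\neq0$.

\begin{lemma}\label{lem:codim}
Let $Q$ be a quotient of $X_\Sigma$ as an $R[G_\Sigma]$-module. Put $\mathrm{codim}\,Q=\dim X_\Sigma-\dim Q$.
\begin{enumerate}
\item If $\Phi_\Sigma Q=0$, then $Q(\sigma_\Sigma)=0$ and $\mathrm{codim}\,Q\geq1$.
\item Let $\Sigma=\{v\}$. If $\Phi_vQ=0$ and $Q$ is killed by some $g\notin\fm_{R_v}R$, then $\mathrm{codim}\,Q\geq2$.
\item Let $\Sigma=S_p$. If $\Phi_{\{v\}^c}Q=0$ for every $v$, then $\mathrm{codim}\,Q\geq2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $Z=\Spec R/I_\Sigma$, and let $Z'\subset Z$ be the support of $(Q/I_\Sigma Q)_{K^1_\Sigma}$. Use the weights of the previous proof. If $f$ kills $(Q/I_\Sigma Q)_{K^1_\Sigma}$ and $\delta$ is small, then the symbol of $f$ kills $\gr(Q/I_\Sigma Q)$. So $\Ch(Q/I_\Sigma Q)$ lies in the product of $\cN_\Sigma$ and the tangent cone of $Z'$. The ideal $I_\Sigma$ has $d_\Sigma+1$ generators, so $\mathrm{codim}\,Q\geq\mathrm{codim}_ZZ'$.

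Suppose that $Q(\sigma_{\Sigma_1})\neq0$ for some $\Sigma_1\subset\Sigma$. By (A3), $\PS_{\Sigma_1}$ embeds in $Q^\vee$, so $\Phi_{\Sigma_1}Q\neq0$. Now use (A4).

In case (1), $Z'$ is a proper closed subset of $Z$. In case (2), $Z'$ lies in the preimage of a proper closed subset of $\Spec R_v/I_v$. Each component of this preimage contains $\Spec R/\fm_{R_v}R$, so $g$ does not vanish on it. In case (3), every Serre weight of $Q$ differs from $\sigma$ at two or more places.
\end{proof}

Put $H=\Phi M$. It is a finite free $R$-module, and it is nonzero by Lemma \ref{lem:codim}(1). By ($\Phi$2) and Proposition \ref{prop:upper},
\begin{equation}\label{eq:rank}
\operatorname{rank}H\leq2\beta/p^D\leq h_0 .
\end{equation}

\subsection{Good arcs}
An \emph{arc} is a local map $y:R\to\F'[[t]]$, with $\F'/\F$ finite. Write $X_y=X\hotimes_{R,y}\F'[[t]]$.

\begin{defn}
An arc is \emph{$\Sigma$-good} if there are a lift $\tilde y:R\to\cO'[[t]]$, a weight $\omega$ for $t$ and a point $a\in\cU_\Sigma(\ovl\F)$ with the following property. For all large $m$, all $i$ and all $j\in\cJ_\Sigma$, we have $\val_m(\tilde y\Theta_{i,j})\geq i\ell_m$, and the class of $\tilde y\Theta_{i,j}$ in degree $i\ell_m$ becomes, at $t=1$, the value of \eqref{eq:symbol} at $c=a$.
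\end{defn}

This depends only on the restriction of $y$ to $R_\Sigma$. It is preserved by finite extension of $\F'((t))$, which only rescales $a$.

\begin{prop}\label{prop:arcs}
Let $g\in\ovl R$ be nonzero. There is an $S_p$-good arc $y$ with $y(g)\neq0$.
\end{prop}
\begin{proof}
Choose a surjection $\F[[z]]\to\ovl R$, where $z$ is a finite set of variables. View $\ovl M$ as a module over $\Lambda=\ovl S[[z]][[K^1]]$. Give the variables of $\ovl S$ weight $1$, and give the $z$ weight $1/k$ for a large integer $k$. Since $\ovl M$ is finite free over $\ovl S[[K^1]]$, its characteristic variety is the linear space $z=0$.

The module $\ovl M/g\ovl M$ has smaller dimension. So there is a homogeneous polynomial $f$ which is nonzero on $z=0$, and which vanishes on $\Ch(\ovl M/g\ovl M)$ and wherever $c\notin\cU$.

Form the Rees algebra of $\Lambda$, with parameter $t$ of weight $1/k$. Localize it at the lifts of powers of $f$, and complete $t$-adically. We get an $\F[[t]]$-algebra $\mathbf A^\circ$ with $\mathbf A^\circ/t=(\gr\Lambda)[1/f]$. Put $\mathbf A=\mathbf A^\circ[1/t]$. Then $\mathbf A\otimes\ovl M$ is nonzero, and $g$ acts surjectively on it. Let $W$ be a simple quotient.

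We use the Quillen lemma of Ardakov and Wadsley \cite[\S8]{AW}: over a complete discretely valued field of any characteristic, an endomorphism of a simple module over an almost commutative affinoid algebra with commutative Gorenstein slice is algebraic. So the central elements $z\in t\mathbf A^\circ$ act on $W$ through the maximal ideal of a finite extension of $\F((t))$. This defines an arc $y$ with $y(g)\neq0$, and a nonzero map $M_y\to W$. From now on $t$ denotes a uniformizer of this extension, and $\omega$ is its weight.

Filter $W$ by the multiples of a lattice, and shift the filtration so that $\gr M_y\to\gr W$ is nonzero. Both $t$ and $f$ are invertible on $\gr W$. So $\Ch(M_y)$ contains a point $(1,\xi)$ with $c(\xi)\in\cU$.

Choose any lift $\tilde y$. By flatness, Lemma \ref{lem:casimir} applies to it. Each $\boldsymbol\varpi$-coefficient of the symbol of $\tilde y\Theta_{i,j}$ is a monomial in $t$. If $\val_m(\tilde y\Theta_{i,j})<i\ell_m$, such a monomial would vanish at $t=1$, which is impossible. So the inequality holds, and evaluating at $(1,\xi)$ shows that $y$ is good with $a=c(\xi)$.
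\end{proof}

\begin{prop}\label{prop:div}
Let $X$ be $X_\Sigma$ or $X'_\Sigma$, and let $y$ be a $\Sigma$-good arc which factors through its base. If $Y$ is a $t$-torsion free $G_\Sigma$-subquotient of $X_y$, then $\beta_\Sigma$ divides $e(Y/tY)$.
\end{prop}
\begin{proof}
After a finite extension we may assume that $1/\omega$ is an integer. We apply Lemma \ref{lem:casimir} to $X_\Sigma$, or to $M$ if $X=X'_\Sigma$.

If $t$ has weight greater than $\omega$, then $\val_m(\tilde y\Theta_{i,j})>i\ell_m$ for large $m$. So $\Ch(Y)\subset\A^1\times\cN_\Sigma$. By Lemma \ref{lem:const}, at the weight $\omega$ itself we have $\omega\,e_{D_\Sigma+1}(Y)=e(Y/tY)$.

At that weight, $\Ch(Y)$ lies in the scheme $\mathcal Y$ defined by
\[
c_{i,l,j}=a_{i,l,j}\,t^{(i+l(p-1))/\omega}.
\]
By Proposition \ref{prop:hitchin}, $\mathcal Y$ is a reduced complete intersection of dimension $D_\Sigma+1$, and $\GL_n(k_\Sigma)$ permutes its geometric components transitively. Its multiplicity is $\beta_\Sigma/\omega$. The top-dimensional cycle of $\gr Y$ is invariant under this group, so it is an integer multiple of $[\mathcal Y]$.
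\end{proof}

\begin{cor}\label{cor:mult}
We have $e(M/\fm M)=\beta$. In the setting of Proposition \ref{prop:div}, the length of $\Phi_\Sigma X\otimes_y\ovl{\F'((t))}$ as a module over the $E_v$, $v\in\Sigma$, is at most $\lambda_0^d\mu(X)$.
\end{cor}
\begin{proof}
The number $e(M/\fm M)$ is a positive multiple of $\beta$, and it is less than $2\beta$.

Pass to a finite extension over which a composition series is defined. By ($\Phi$3), it comes from a chain of saturated submodules of $X_y$. Each graded piece $Y$ has $\Phi_\Sigma(Y/tY)\neq0$. So $e(Y/tY)$ is positive, and hence at least $\beta_\Sigma$. Now apply Proposition \ref{prop:upper}.
\end{proof}

\section{Results for patched modules}\label{sec:patch}

\subsection{Factorization in finite rank}
Let $\cE_\Sigma\subset\End_R(H)$ be the $R$-algebra generated by the $E_v$ for $v\in\Sigma$.

By Corollary \ref{cor:mult}, $H$ is absolutely simple along a good arc. So $\cE\otimes\Frac R=\End(H\otimes\Frac R)$. The commuting algebras $\cE_v\otimes\Frac R$ generate this matrix algebra. They are therefore central simple, and it is their tensor product. Let $h_\Sigma$ be the degree of $\cE_\Sigma\otimes\Frac R$, and put
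\[
\cA_\Sigma=(\cE_\Sigma\otimes\Frac R)\cap\End_R(H).
\]

\begin{lemma}\label{lem:mu}
The action of the $E_w$, $w\in\Sigma^c$, on $X_\Sigma$ extends to an action of $\cE_{\Sigma^c}$. Moreover $\mu(X_\Sigma)\leq h_{\Sigma^c}$.
\end{lemma}
\begin{proof}
Take an endomorphism of $X_\Sigma$ which vanishes on $\Phi_\Sigma X_\Sigma=H$. Its image has smaller dimension by Lemma \ref{lem:codim}(1), so it is zero by purity. This proves the first claim.

Next, $X_\Sigma(\sigma_\Sigma)=\Phi_{\Sigma^c}X'_{\Sigma^c}$ is a free $R/I_\Sigma$-module of rank $\mu(X_\Sigma)$. Take a good arc and set the coordinates of $R_\Sigma$ to zero. The result is $\Sigma^c$-good and factors through $R/I_\Sigma$. Along it, this module is absolutely simple by Corollary \ref{cor:mult}. But $\cE_{\Sigma^c}$ satisfies the standard polynomial identity of degree $2h_{\Sigma^c}$. So its absolutely simple modules have dimension at most $h_{\Sigma^c}$.
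\end{proof}

\begin{lemma}\label{lem:divisor}
Let $\fp\subset R$ be a prime of height one. If $\fp\subset\fm_{R_v}R$, then $(\cE_{\{v\}^c})_\fp$ is an Azumaya algebra. Otherwise $(\cE_v)_\fp$ is an Azumaya algebra.
\end{lemma}
\begin{proof}
Let $\Sigma$ be $\{v\}^c$ in the first case and $\{v\}$ in the second. We first find a $\Sigma$-good arc which kills $\fp$.

In the first case, take a good arc and set the coordinates of $R_v$ to zero. In the second case, write $\fp=(g)$ and keep a good arc on $R_v$. The series $g$ is nonzero modulo $\fm_{R_v}$. By Weierstrass preparation we can solve $g=0$ for the remaining coordinates, over a finite extension.

By Corollary \ref{cor:mult}, Lemma \ref{lem:mu} and \eqref{eq:rank}, the length of $H$ as an $\cE_\Sigma$-module along this arc is less than $h_{\Sigma^c}+1$. Length can only increase under specialization. So the geometric fibre of $H$ at $\fp$ has length at most $h_{\Sigma^c}$, and it has a simple constituent of dimension at least $h_\Sigma$. The algebra $(\cE_\Sigma)_\fp/\fp$ has dimension $h_\Sigma^2$, so it is central simple.
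\end{proof}

\begin{prop}\label{prop:H}
There are free $R$-modules $H_v$ with $\cA_v=\End_R(H_v)$ and $H\cong\bigotimes_{v,R}H_v$ compatibly with the actions.
\end{prop}
\begin{proof}
By Lemma \ref{lem:divisor}, at each prime $\fp$ of height one $\End(H)_\fp$ is the tensor product of the Azumaya algebras $(\cA_v)_\fp$ and $(\cA_{\{v\}^c})_\fp$. Consider the orthogonal projection onto $\cE_v\otimes\Frac R$ for the trace form. It is the partial trace divided by $h_{\{v\}^c}$, which is a unit as $p>h_0$. So it is integral at each such $\fp$, and hence it preserves $\End_R(H)$.

Thus $\cA_v$ is a free direct summand on which the reduced trace form is perfect. It is therefore an Azumaya algebra. Since $R$ is complete with finite residue field, it is a matrix algebra. The $\cA_v$ commute, and the product of their degrees is the rank of $H$.
\end{proof}

\subsection{Factorization of the arithmetic module}
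Put $H^v=\bigotimes_{w\neq v}H_w$, so that $\cA_{\{v\}^c}=\End_R(H^v)$.

\begin{prop}\label{prop:Mv}
There is an $R[G_v]$-module $M_v$ with $X_v\cong M_v\otimes_RH^v$ and $\Phi_vM_v=H_v$, compatibly with Proposition \ref{prop:H}.
\end{prop}
\begin{proof}
It suffices to extend the action of $\cE_{\{v\}^c}$ on $X_v$ to $\cA_{\{v\}^c}$. Let $a\in\cA_{\{v\}^c}$, and choose $g\neq0$ in $R$ with $ga\in\cE_{\{v\}^c}$. We show that the endomorphism $ga$ of $X_v$ is divisible by $g$. As $X_v$ is a product of copies of the factorial ring $R$, we may treat each prime power $g_0^k$ dividing $g$ separately.

Suppose that $g_0\in\fm_{R_v}R$. By Lemma \ref{lem:divisor} there is $g'$ prime to $g_0$ with $g'a\in\cE_{\{v\}^c}$. Then $g'\cdot(ga)=g\cdot(g'a)$ on $X_v$, so $g_0^k$ divides $ga$.

Suppose that $g_0\notin\fm_{R_v}R$. The image of $ga$ in $X_v/g_0^kX_v$ is a quotient of $X_v$ which is killed by $\Phi_v$ and by $g_0^k$. By Lemma \ref{lem:codim}(2) it has codimension at least two. The module $X_v/g_0^kX_v$ is Cohen--Macaulay of codimension one, so the image is zero.
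\end{proof}

Each $M_v$ is a direct summand of $X_v$. By Proposition \ref{prop:upper} and Lemma \ref{lem:mu}, $e(M_v/\fm M_v)<2\beta_v$.

Put $M'=\widehat\bigotimes_{v,R}M_v$. It is flat over $R$, and its closed fibre is a tensor product of Cohen--Macaulay modules. So it is Cohen--Macaulay of the same dimension as $M$. It inherits (A3), (A4) and the bound on characteristic varieties from the $M_v$. Hence Lemma \ref{lem:codim} holds for quotients of $M'$, with the same proof.

\begin{lemma}\label{lem:nosub}
A closed $R[G]$-submodule of $M$ or $M'$ which is killed by $\Phi$ is zero.
\end{lemma}
\begin{proof}
Let $(X,\Sigma)$ be $(M,S_p)$ or $(M_v,\{v\})$. Suppose that $Y\subset X$ is a nonzero submodule with $\Phi_\Sigma Y=0$. After saturating, $Y$ contains an element not divisible by $\varpi$. As $X$ is a product of copies of $R$, Proposition \ref{prop:arcs} gives a good arc $y$ along which this element is nonzero.

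Let $Y_1$ be the saturation of the image of $Y$ in $X_y$. It is killed by $\Phi_\Sigma$. By purity it has full dimension. The quotient $X_y/Y_1$ also has full dimension, since $\Phi_\Sigma$ does not kill it. Proposition \ref{prop:div} now gives $e(X/\fm X)\geq2\beta_\Sigma$, a contradiction.

As an $R[G_v]$-module, $M'$ is a product of copies of $M_v$. So a nonzero submodule $Y$ has $\Phi_vY\neq0$. This is a submodule of $H_v\otimes\widehat\bigotimes_{w\neq v}M_w$, and we repeat the argument at the remaining places.
\end{proof}

\begin{thm}\label{thm:main}
Suppose that each $\rhobar_v$ is $N$-ordinary, with $N$ large in terms of $n$ and $\#\cJ$. For any minimal arithmetic module $M$, there is an isomorphism of $R[G]$-modules $M\cong\widehat\bigotimes_{v,R}M_v$, with each $M_v$ flat over $R$.
\end{thm}
\begin{proof}
Proposition \ref{prop:Mv} gives isomorphisms $\Phi_{\{v\}^c}M'\cong\Phi_{\{v\}^c}M$. After applying $\Phi_v$, they all induce the same isomorphism $\Phi M'\cong H$. By ($\Phi$3), the graph of the $v$-th isomorphism generates a submodule $\mathcal G_v\subset M'\oplus M$ with $\Phi_{\{v\}^c}\mathcal G_v$ equal to this graph.

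Put $\mathcal G=\sum_v\mathcal G_v$. Then $\Phi\mathcal G$ is the graph of $\Phi M'\cong H$. So $\Phi$ kills $\mathcal G\cap M$ and $\mathcal G\cap M'$, and both are zero by Lemma \ref{lem:nosub}. Thus $\mathcal G$ embeds in $M$ and in $M'$.

Both cokernels are killed by every $\Phi_{\{v\}^c}$. By Lemma \ref{lem:codim}(3) they have codimension at least two. So $\Hom$ and $\Ext^1$ from either cokernel to $M$ or $M'$ vanish, over $R[[K']]$ for any open $K'\subset K^1$.

Hence $\mathcal G\to M$ extends uniquely to $M'\to M$, and $\mathcal G\to M'$ extends uniquely to $M\to M'$. By uniqueness these maps are $G$-equivariant and mutually inverse.
\end{proof}

For a local map $x:R\to\cO_x$ to a finite extension of $\cO$, let $\Pi_x^\circ$ and $\Pi^\circ_{v,x}$ be the continuous $\cO_x$-duals of $M\otimes_{R,x}\cO_x$ and $M_v\otimes_{R,x}\cO_x$. Put $\Pi_x=\Pi_x^\circ[1/p]$ and $\Pi_{v,x}=\Pi_{v,x}^\circ[1/p]$.

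\begin{cor}\label{cor:lattice}
Put $\pi=(M/\fm M)^\vee$.
\begin{enumerate}
\item $\pi\cong\bigotimes_v\Hom_{K_{\{v\}^c}}(\sigma_{\{v\}^c},\pi)$.
\item $\Pi_x^\circ\cong\widehat\bigotimes_v\Pi_{v,x}^\circ$.
\item Let $\theta=\bigotimes_v\theta_v$ be a finite-dimensional continuous absolutely irreducible representation of $K$ with $\Hom_K(\theta,\Pi_x)$ one-dimensional. Then $\theta\cap\Pi^\circ_x=\bigotimes_v(\theta_v\cap\Pi_{v,x}^\circ)$.
\end{enumerate}
\end{cor}
\begin{proof}
The module $M(\sigma)$ is free of rank one over $R/I$. So $\sigma_v$ occurs once in the $K_v$-socle of $(M_v/\fm M_v)^\vee$, which gives (1). Part (2) follows by duality.

For (3), $\Hom_K(\theta,\Pi_x)$ is the tensor product of the spaces $\Hom_{K_v}(\theta_v,\Pi_{v,x})$. So each of them is a line. A tensor product of saturated lattices is saturated.
\end{proof}

\subsection{Global applications}\label{sec:global}
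We return to the setting of the introduction. The minimal level is that of \cite[\S5.4]{LLHLM}: it is maximal at the places where $\rbar$ is unramified, and we take a lattice in the minimally ramified type at each ramified place away from $p$. If an auxiliary place is used to make the level small, we choose it and impose Hecke eigenvalues there as in \cite[\S2.3]{CEG}.

The construction of \cite[\S2]{CEG}, carried out at all places above $p$ as in \cite[Appendix A]{MLM}, gives $M_\infty$ with $(M_\infty/\fm M_\infty)^\vee=\pi(\rbar)$. The ring $R_\infty$ is a power series ring over $\widehat\bigotimes R_v$. Axioms (A1) and (A2) are the usual projectivity and local-global compatibility; in (A2) the quotient is a union of potentially semistable deformation spaces. For each type, the patched module has generic rank at most one over the corresponding deformation ring. We normalize Serre weights, types and the components $\mathcal C_{\sigma'}$ of the Emerton--Gee stack as in \cite{MLM,LLHLM}, and put $\eta=(n-1,\dots,0)$.

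\begin{prop}
For $N$ large in terms of $n$, the module $M_\infty$ satisfies \textup{(A3)}, \textup{(A4)} and \textup{(A5)}.
\end{prop}
\begin{proof}
Let $\tau_v$ be the principal series inertial type given by the Teichm\"uller lifts of the $\prod_j\omega_j^{\lambda_{a,j}}$. The associated type has a lattice, induced from the Iwahori subgroup, with cosocle $\sigma_v$.

For $\bigoplus\chi_a$ the shape with respect to $\tau_v$ is a translation. So its deformation ring of type $(\eta,\tau_v)$ is formally smooth \cite[\S3.4]{LLL}, and it equals its ordinary component. A lift of $\rhobar_v$ of this type also has a lattice with reduction $\bigoplus\chi_a$, so it is ordinary.

The ordinary lifts of $\rhobar_v$ of this type form a smooth subscheme of codimension $d_v$. In the coordinates of Lemma \ref{lem:coord}, it is obtained by setting $x_{ab,j}=0$ for $a>b$ and fixing the $x_{aa,j}$. So the deformation ring of type $(\eta,\tau_v)$ is smooth, with special fibre $R_v/I_v$. This special fibre is a branch of $\mathcal C_{\sigma_v}$.

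Hence $I_v$ kills $M_\infty(\sigma_v)$. The spherical Hecke operators of $\sigma_v$ are induced by the $U_p$-operators on the lattice. These act by the normalized products of Frobenius eigenvalues, which are units on the ordinary locus. This gives (A3). The patched module of the tensor product of these lattices is free of rank at most one, which gives (A5).

For (A4), let $\sigma'\neq\sigma_v$ with $M_\infty(\sigma')\neq0$. By weight elimination \cite{Enns,LLL}, $\sigma'$ is as deep as we like when $N$ is large.

In case (i), we use \cite[Proposition 2.3.12]{MLM}. It shows that a weight which occurs in every generic tame type containing $\sigma'$ is either $\sigma'$ or lies in an alcove of smaller length. So some generic tame type $\tau'$ contains $\sigma'$ but not $\sigma_v$. The components of the special fibre of the stack of type $(\eta,\tau')$ are among the $\mathcal C_{\sigma''}$ with $\sigma''$ a constituent of that type \cite[\S7.4]{MLM}. So the ideal of its deformation ring is not contained in $I_v$, and this ideal kills $M_\infty(\sigma')$.

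In case (ii), \cite[\S5.2]{LLHLM} shows that the patched module of any Serre weight with $v$-component $\sigma'$ is supported over $\mathcal C_{\sigma'}$. Choose $g\in I_v$ which vanishes on no branch of a component other than $\mathcal C_{\sigma_v}$. Then $g$ is injective on these Cohen--Macaulay modules. By d\'evissage it is injective on $M_\infty(\sigma')$. Let $J\subset R_v$ be the ideal of the special fibre of a tame deformation ring which kills $M_\infty(\sigma')$. If $J\subset I_v$, then $I_v$ is a minimal prime of $J$. So some element outside $I_v$ multiplies a power of $g$ into $J$, and this element kills $M_\infty(\sigma')$.
\end{proof}

Thus $M_\infty$ is a minimal arithmetic module. Theorem \ref{thm:A} is Corollary \ref{cor:lattice}(1). Theorem \ref{thm:B} is Theorem \ref{thm:main} together with Corollary \ref{cor:lattice}(2) and (3). Theorem \ref{thm:C} is the first assertion of Corollary \ref{cor:mult}.

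\end{document}
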